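\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\BB}{\mathcal B}
\newcommand{\II}{\mathcal I}
\newcommand{\KK}{\mathcal K}
\newcommand{\nb}{\bar n}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Totally Geodesic Surfaces and Strong Scarring on $SL(2,\C)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all quantum limits without full support on a closed hyperbolic three manifold, for automorphic forms whose weight and spectral parameter both vary freely. They are exactly the finite convex combinations of Liouville measures of closed totally geodesic surfaces. In particular, quantum unique ergodicity fails in the weight aspect on every manifold containing such a surface. We also identify the forms responsible. They are Poincar\'e series with spectral parameter zero, and a form orthogonal to them has mass on any given open set bounded below, uniformly over the unitary dual of $SL(2,\C)$. No arithmetic assumption is made.
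\end{abstract}

\section{Introduction}

Let $Y$ be a closed manifold of negative curvature. A basic question in quantum chaos is whether eigenfunctions on $Y$ can scar strongly, which we take to mean that in the high energy limit all their mass collects on a proper closed subset of $S^*Y$. The quantum unique ergodicity (QUE) conjecture of Rudnick and Sarnak \cite{RS} predicts that Laplace eigenfunctions never do, and that their only limit is Liouville measure.

When $Y$ is a hyperbolic three manifold, Laplace eigenfunctions account for only one line in the unitary dual of $SL(2,\C)$, which is indexed by a weight $k$ and a spectral parameter $r$. Marshall \cite{Ma1} formulated QUE for each fixed weight, and related it to triple product $L$ functions for Hecke eigenforms on Bianchi manifolds. In \cite{Ma2} he studied the equidistribution of Hecke eigenforms in the opposite regime, where $r=0$ and $k\to\infty$. For spherical Hecke eigenforms QUE has since been proved by Shem-Tov and Silberman \cite{SS}.

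Much less is known without Hecke operators. Dyatlov and Jin \cite{DJ} showed that quantum limits on hyperbolic surfaces have full support. For Laplace eigenfunctions in dimension three, Anantharaman and Nonnenmacher \cite{AN} showed that limits have entropy at least $1$. Kim and Miller \cite{KM}, using Cohen's fractal uncertainty principle \cite{Co}, showed that the support is either everything or contains the unit cotangent bundle of a totally geodesic surface. Neither result excludes the Liouville measure of such a surface, whose entropy is exactly $1$.

We shall solve the strong scarring problem on closed hyperbolic three manifolds for the whole unitary dual at once. The measures left over by \cite{AN,KM} do occur, as limits of exact eigenfunctions of growing weight. They are the only limits without full support, and each arises in only one way, from a Poincar\'e series with $r=0$. We do not address the remaining question of whether a limit with full support must be Liouville measure.

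The Poincar\'e series we use are of a classical kind. They are built from the discrete series of $SL(2,\R)\backslash SL(2,\C)$ \cite{FJ}, as in the work of Tong and Wang \cite{TW}, and Millson \cite{Mi} showed that totally geodesic hypersurfaces produce cohomology in these weights. Their scarring is a nonlinear counterpart of Kelmer's scars for higher dimensional cat maps \cite{Ke}. Most of our work goes into the converse. Like \cite{AN,DJ}, we exploit the Fourier duality between the two ends of an interval of Ehrenfest length. Instead of a fractal uncertainty principle, we extract a limiting tempered distribution and apply a version of Kashiwara's watermelon theorem \cite{Sj} to it. With Ratner's theorem, used as in \cite{KM}, this confines the limit to finitely many surfaces. A typical orbit might still jump from one sheet of these surfaces to another, too rarely for the limit to notice, and the main step is to rule this out. It then follows that the form has a nonzero period along one of the surfaces.

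Section \ref{notation} contains our notation and section \ref{results} the precise statements. We establish the basic properties of the microlocal lift in section \ref{limits} and construct the scars in section \ref{poincare}. The three steps of the converse occupy sections \ref{support}, \ref{plane} and \ref{periods}. In section \ref{conclusion} we deduce the main theorems and interpret them geometrically.

\section{Notation}
\label{notation}

Let $G=SL(2,\C)$, $K=SU(2)$ and $H=SL(2,\R)$. Let $\Gamma\subset G$ be a torsion free cocompact lattice, and give $X=\Gamma\backslash G$ and $Y=X/K$ their natural probability measures. We write $N,\bar N,A,M$ for the groups of matrices
\[
n(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix},\quad
\nb(w)=\begin{pmatrix}1&0\\w&1\end{pmatrix},\quad
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\quad
m_\vartheta=\begin{pmatrix}e^{i\vartheta}&0\\0&e^{-i\vartheta}\end{pmatrix}.
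\]
Then $X/M=S^*Y$, and $A$ acts as the geodesic flow. We write $u=u_1+iu_2$, and similarly for $z$ and $w$. Implied constants may depend on $\Gamma$ and on any finite set of surfaces under discussion.

\subsection{Representations and Lifts}

For an integer $k\ge0$ and $r\in\R$ let $\chi(t)=(t/|t|)^k|t|^{2ir}$. The representation $\pi=\pi_{k,r}$ acts on $L^2(\C)$ by
\[
\pi(g^{-1})\psi(u)=\chi(cu+d)|cu+d|^{-2}\,\psi\Big(\frac{au+b}{cu+d}\Big),\qquad g=\begin{pmatrix}a&b\\c&d\end{pmatrix}.
\]
Only finitely many other irreducible representations occur in $L^2(X)$, and we ignore them. Put
\[
\zeta=2r-ik,\qquad \Lambda=|\zeta|,\qquad \omega=\zeta/\Lambda,\qquad T=\log\Lambda .
\]
The element $n(z)$ acts as translation by $z$, and the generator of $s\mapsto\pi(\nb(sw/\Lambda))$ is
\begin{equation}\label{generator}
-i\re(\omega wu)+\Lambda^{-1}E_w,\qquad E_w=wu^2\partial_u+\bar w\bar u^2\partial_{\bar u}+2\re(wu).
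\end{equation}

Let $R:\pi\to L^2(X)$ be an isometric $G$-map. The $K$-types of $\pi$ are the representations $\rho_l$ of dimension $l+1$, for $l=k,k+2,\dots$. If $\{v_i\}$ is an orthonormal basis of $\rho_l$, then
\[
s=(l+1)^{-1/2}\sum_i R(v_i)\otimes v_i^*
\]
is a section of $X\times_K\rho_l^*$ of norm one. Following \cite{Ma1}, we call it an automorphic section. We fix $l_0\ge0$ and always assume that $l\le k+l_0$. This allows the minimal $K$-type of every representation, as well as any fixed bundle.

Let $\varphi$ be the positive multiple of $e^{-|u|^2/2}$ of norm one, and define
\[
\varphi_\tau(u)=e^\tau\varphi(e^\tau u),\qquad \Phi_\tau=R\varphi_\tau,\qquad d\nu_\tau=|\Phi_\tau|^2dx .
\]
We have $\Phi_\tau(x)=e^{ir\tau}\Phi_0(xa_{-\tau})$. Thus $\nu_\tau$ is the image of $\nu_0$ under $x\mapsto xa_\tau$, and it is an $M$-invariant probability measure. The microlocal lift of $R$ is $\mu_R=\nu_{T/2}$. This is a version of the representation theoretic lifts of \cite{SV,BO,Ma1,NV}. A quantum limit is a weak limit of lifts $\mu_{R_n}$ with $\Lambda_n\to\infty$. We usually suppress the index $n$.

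\subsection{Surfaces and Planes}

By a surface we mean a closed immersed totally geodesic surface $\Sigma\subset Y$. The preimage of $S^*\Sigma$ in $X$ is $\OO M$, where $\OO$ is a closed $H$-orbit, unique up to translation by $m_{\pi/2}$. We let $\mu_\Sigma$ be the $M$-average of the invariant probability measure on $\OO$. It is the Liouville measure of $\Sigma$.

The stabiliser of the Hermitian form $Q_0(v)=2\operatorname{Im}(v_1\bar v_2)$ on $\C^2$ is $H$. Writing $(Q_0\circ g)(u,1)=\alpha|u|^2+2\re(\bar\beta u)+\gamma$, we identify $H\backslash G$ with the set of $q=(\alpha,\beta,\gamma)\in\R\times\C\times\R$ with $|\beta|^2-\alpha\gamma=1$. The invariant measure is $d\alpha\,d\gamma\,d\arg\beta$, and the right action is
\begin{equation}\label{action}
\begin{aligned}
q\cdot n(z)&=(\alpha,\ \beta+\alpha z,\ \gamma+2\re(\bar\beta z)+\alpha|z|^2),\\
q\cdot \nb(w)&=(\alpha+2\re(\beta w)+\gamma|w|^2,\ \beta+\gamma\bar w,\ \gamma),\\
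q\cdot a_tm_\vartheta&=(e^t\alpha,\ e^{-2i\vartheta}\beta,\ e^{-t}\gamma).
\end{aligned}
\end{equation}
The point $q$ represents an oriented plane in $G/K$, whose distance $d$ from the base point satisfies $\sinh d=|\alpha+\gamma|/2$.

For $x\in X$ let $\QQ_\OO(x)=\{Q_0\circ g:x\in\OO g\}$. These are the lifts of $\Sigma$, seen from the frame $x$. Because $\OO$ and $X$ are compact, there are $O(B^2)$ of them with $|q|\le B$, and those in any fixed bounded set are uniformly separated. We have the unfolding formula
\begin{equation}\label{unfold}
\int_X b(x)\sum_{q\in\QQ_\OO(x)}F(q)\,dx=c_\OO\int_{H\backslash G}F(Q_0\circ g)\int_\OO b(yg)\,dy\,dg .
\end{equation}
The period of $R$ on $\OO$ is the functional $\psi\mapsto\int_\OO R\psi$ on smooth vectors.

\section{Statement of Results}
\label{results}

In section \ref{poincare} we attach to each surface $\Sigma$ and each even $k\ge4$ a Poincar\'e series $R_{\Sigma,k}:\pi_{k,0}\to L^2(X)$. We normalise it to be an isometry when it is nonzero.

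\begin{theorem}\label{scars}
The map $R_{\Sigma,k}$ is nonzero for all large $k$ divisible by $4$. As $k\to\infty$ through weights for which it is nonzero, its microlocal lift tends to $\mu_\Sigma$, and the mass of the associated section tends to normalised area measure on $\Sigma$.
\end{theorem}

Our main theorem says that these are the only strong scars.

\begin{theorem}\label{main}
Let $\mu$ be the quantum limit of a sequence $R_n:\pi_{k_n,r_n}\to L^2(X)$. Then either $\supp\mu=X$, or $\mu=\sum c_i\mu_{\Sigma_i}$ is a finite convex combination of Liouville measures of surfaces. Every such combination occurs. In the second case $r_n=0$ and $k_n$ is even for all large $n$, and the distance from $R_n$ to the span of the $R_{\Sigma_i,k_n}$ tends to zero.
\end{theorem}

There is a corresponding inequality for individual forms.

\begin{theorem}\label{mass}
Let $U\subset Y$ be open and nonempty, and let $\Sigma_1,\dots,\Sigma_p$ be the surfaces disjoint from $U$, which are finite in number. There is $c=c(\Gamma,U,l_0)>0$ such that
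\[
\int_U|s|^2\ge c
\]
for every automorphic section $s$ of any weight and spectral parameter, subject to one condition: when $r=0$ and $k\ge4$ is even, $R$ must be orthogonal to $R_{\Sigma_1,k},\dots,R_{\Sigma_p,k}$.
\end{theorem}

In particular, in the fixed weight setting of \cite{Ma1} every quantum limit on a closed manifold has full support. We shall deduce theorems \ref{main} and \ref{mass} from the following proposition.

\begin{prop}\label{key}
Suppose that $\mu_{R_n}\to\mu$ with $\Lambda_n\to\infty$ and $\supp\mu\ne X$. Then $\supp\mu$ is a finite union of sets $\OO M$, and $r_n/k_n\to0$. For all large $n$, the period of $R_n$ on one of the closed $H$-orbits in $\supp\mu$ is nonzero.
\end{prop}

\section{Invariance of the Lift}
\label{limits}

For a bounded function $b$ on $X$ let $\Op(b)=R^*bR$. Its norm is at most $\|b\|_\infty$, and $\pi(g)\Op(b)\pi(g)^{-1}=\Op(b(\cdot\,g))$. We write $\nabla_N$ and $\nabla_{\bar N}$ for right derivatives along $N$ and $\bar N$.

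\begin{lemma}\label{derivative}
If $b$ is real and Lipschitz, then
\[
\Big|\frac{d}{d\tau}\nu_\tau(b)\Big|\ll e^{-\tau}\|\nabla_Nb\|_\infty+e^{\tau-T}\|\nabla_{\bar N}b\|_\infty+e^{-T}\|b\|_\infty .
\]
\end{lemma}

\begin{proof}
Replacing $b$ with $b(\cdot\,a_\tau)$, we may assume $\tau=0$. Let $C_i=u_i-\partial/\partial u_i$. The derivative of $\varphi_\tau$ at $0$ is $(1-|u|^2)\varphi=-\frac12\sum C_i(u_i\varphi)$, and $C_i^*\varphi=0$. The derivative of $\nu_\tau(b)$ is therefore
\[
-\re\sum_i\langle[\Op(b),C_i]u_i\varphi,\varphi\rangle .
\]
By (\ref{generator}), $C_i$ is a bounded linear combination of generators of $N$, generators of $\bar N$ divided by $\Lambda$, and operators $\Lambda^{-1}E_w$ with $|w|=1$. These give the three terms of the bound.
\end{proof}

It follows that a quantum limit $\mu$ is $MA$-invariant, and that for smooth $b$ and $L\le\tau_n\le T_n-L$,
\begin{equation}\label{interior}
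\limsup_{n\to\infty}|\nu_{\tau_n}(b)-\mu(b)|\ll_b e^{-L}.
\end{equation}

We shall also apply the lemma to sets which depend on long pieces of orbit. For $E\subset X$ and $t_1\le t_2$, define the thickening
\[
E[t_1,t_2]=E\cdot\{n(z)\nb(w)a_tm:\ |z|\le e^{t_1},\ |w|\le e^{-t_2},\ |t|\le1,\ m\in M\}.
\]
There is a Lipschitz function $b$ with
\begin{equation}\label{cutoff}
1_E\le b\le 1_{E[t_1,t_2]},\qquad \nabla_Nb\ll e^{-t_1},\qquad\nabla_{\bar N}b\ll e^{t_2}.
\end{equation}
Indeed, we may take $b=\max(0,1-C\,d(\cdot,E))$ for a large constant $C$, where $d$ comes from the left invariant metric in which lengths along $N$ and $\bar N$ are multiplied by $e^{-t_1}$ and $e^{t_2}$.

We call $[-\tau,T-\tau]$ the \emph{window} of $\nu_\tau$. Integrating lemma \ref{derivative} for this $b$ gives the following.

\begin{lemma}\label{shift}
If $d\ge 0$ and $[t_1-d,t_2+d]$ lies in the windows of both $\nu_\tau$ and $\nu_{\tau'}$, then
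\[
\nu_\tau(E)\le\nu_{\tau'}(E[t_1,t_2])+O(e^{-d}).
\]
\end{lemma}

Finally, we check that $\mu_R$ lifts the mass of the section $s$, uniformly in $k$ and $r$.

\begin{lemma}\label{project}
For $b\in C^\infty(Y)$ we have $\int_Yb|s|^2=\mu_R(b)+O_{b,l_0}(\Lambda^{-1/2})$.
\end{lemma}

\begin{proof}
Let $m=k/2$. The operator $\Op(b)$ commutes with $K$, so it acts on $\rho_{2j}$ by a scalar $b_j$, and $\int b|s|^2=b_{l/2}$. By the Gelfand--Naimark formulas \cite{GMS}, the component of the generator of $A$ which maps $\rho_{2j-2}$ to $\rho_{2j}$ has norm $\asymp j^{-1}\sqrt{(j^2-m^2)(j^2+r^2)}$. The commutator of this generator with $\Op(b)$ has norm $O_b(1)$. Hence $|b_j-b_{j-1}|\ll \Lambda^{-1}j/\sqrt{j^2-m^2}$, and summing gives
\[
|b_j-b_m|\ll\Lambda^{-1}\sqrt{j^2-m^2}.
\]
In particular $b_{l/2}=b_m+O(\Lambda^{-1/2})$.

The vector $\varphi_{T/2}$ has weight $k$ under $M$, and the generators of $N$ and $\bar N$ map it to vectors of norm $O(\Lambda^{1/2})$. The expectation of the Casimir eigenvalue $j(j+1)$ of $K$ in this vector is therefore $m^2+O(\Lambda)$. By Cauchy--Schwarz, $\mu_R(b)=b_m+O(\Lambda^{-1/2})$.
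\end{proof}

\section{Poincar\'e Series}
\label{poincare}

For a smooth vector $\psi$ let $\II(\psi)=\int_\R\psi(u)\,du$. If $r=0$ and $k$ is even, a change of variables shows that $\II$ is $H$-invariant.

\begin{lemma}\label{functional}
If $k>0$ and the smooth vectors of $\pi_{k,r}$ carry a nonzero continuous $H$-invariant functional, then $k$ is even, $r=0$, and the functional is a multiple of $\II$.
\end{lemma}

\begin{proof}
The weight is even because $-1\in H$. The Lie algebra of $H$ acts by the operators
\[
L_P=P\partial_u+\bar P\partial_{\bar u}+\re P'-\tfrac i2\re(\zeta P'),
\]
where $P(u)$ is a polynomial of degree at most two with real coefficients. A calculation gives
\[
L_{u^2}\psi-2L_u(u_1\psi)+L_1(|u|^2\psi)=-iku_2\psi .
\]
The restriction of the functional to $C_c^\infty(\C)$ is thus a distribution killed by $u_2$ and invariant under real translations. It is therefore $c\II$ for some $c$. This restriction determines the functional, because every smooth vector is a sum of two $H$-translates of elements of $C_c^\infty(\C)$. Hence $c\neq0$, and the identity $\II(L_u\psi)=-ir\II(\psi)$ gives $r=0$.
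\end{proof}

Let $r=0$ and $k=2m\ge4$. The vector $v(u)=(1+|u|^2)^{-m-1}$ is the vector of weight $k$ in $\rho_k$. We claim that, for $q=Q_0\circ g$ and a constant $c_m\ne0$,
\begin{equation}\label{explicit}
\II(\pi(g)v)=c_mf_m(q),\qquad f_m(q)=\bar\beta^m\big(1+\tfrac14(\alpha+\gamma)^2\big)^{-m-1/2}.
\end{equation}
Indeed, $K$ fixes $\alpha+\gamma$ and rotates the vector $((\alpha-\gamma)/2,\beta)\in\R^3$. On each $K$-orbit the left side is a spherical harmonic of degree $m$ and extreme weight, so it is a multiple of $\bar\beta^m$. To find the multiple take $g=n(id)$. Then $q=(0,i,2d)$, and $\int_\R(1+d^2+s^2)^{-m-1}ds$ is proportional to $(1+d^2)^{-m-1/2}$.

For $K$-finite $\psi$ we define, before normalising,
\[
R_{\Sigma,k}\psi(x)=\sum_{Hg\,:\,x\in\OO g}\II(\pi(g)\psi).
\]
We have $1+\frac14(\alpha+\gamma)^2=|\beta|^2+\frac14(\alpha-\gamma)^2\asymp|q|^2$, so $f_m$ is the restriction of a homogeneous function of degree $-m-1$. As $G$ acts linearly on $q$, all right derivatives of $f_m$ are $O(|q|^{-m-1})$. Every $K$-finite vector is a derivative of $v$, so the series converges uniformly with all its derivatives. It defines a $(\mathfrak g,K)$-map into $C^\infty(X)$, which by Schur's lemma extends to a multiple of an isometric $G$-map.

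If $R:\pi_{k,0}\to L^2(X)$ has period $c\,\II$ on $\OO$, then (\ref{unfold}) shows that $\langle Rv,R_{\Sigma,k}v\rangle$ is a positive multiple of $c$. Therefore
\begin{equation}\label{orthogonal}
R\perp R_{\Sigma,k}\quad\Longleftrightarrow\quad\text{the period of $R$ on $\OO$ vanishes.}
\end{equation}

\begin{proof}[Proof of theorem \ref{scars}]
The quantity $|\beta|/(1+\frac14(\alpha+\gamma)^2)$ is $O(|q|^{-1})$. It attains its maximum $1$ only where $\alpha=\gamma=0$, and it equals $1-\frac14(\alpha^2+\gamma^2)+\cdots$ near there. For fixed $\eta>0$, the terms of $\sum_qf_m(q)$ with $|\alpha|+|\gamma|>\eta$ therefore contribute $O(e^{-cm})$ for some $c=c(\eta)>0$. By (\ref{unfold}), the measures $m\sum_q|f_m(q)|^2dx$ converge to a positive multiple of $\mu_\Sigma$.

It remains to treat the cross terms between the $O(1)$ points $q$ with $|\alpha|+|\gamma|\le\eta$. Either $\QQ_\OO(x)$ is always disjoint from its negative, or it is always equal to it. In the second case the terms $\pm q$ are equal when $m$ is even, and the series vanishes identically when $m$ is odd. Cross terms with $q'\ne\pm q$ are supported on a closed set which shrinks, as $\eta\to0$, to the set of frames tangent to a geodesic of self-intersection of $\Sigma$. This set is $\mu_\Sigma$-null, so these terms are negligible by Cauchy--Schwarz.

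Thus $|R_{\Sigma,k}v|^2dx$ tends to $\mu_\Sigma$ after normalisation. Since $\Lambda=2m$, we have $\big\|v/\|v\|-\varphi_{T/2}\big\|\to0$. The theorem now follows from lemma \ref{project}.
\end{proof}

\section{Limits Without Full Support}
\label{support}

In sections \ref{support} to \ref{periods} we assume that $\mu_{R_n}\to\mu$ and that $\KK=\supp\mu$ is not $X$. To prove proposition \ref{key} it suffices to show that every subsequence has a further subsequence satisfying its conclusion. We may therefore pass to subsequences freely, and we assume that $\omega$ converges. In this section we show that $\KK$ is a finite union of sets $\OO M$.

\subsection{A Uniqueness Theorem}

The proof of the following lemma is the subharmonicity argument behind the watermelon theorem; compare \cite{Sj}.

\begin{lemma}\label{line}
Let $f\ne0$ be a tempered distribution on $\R^2$ whose Fourier transform $g$ vanishes on a nonempty open set. Then there is a unit vector $\eta$ such that $\operatorname{dist}(t\eta,\supp f)=o(|t|)$ as $t\to\pm\infty$.
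\end{lemma}

\begin{proof}
Translating $g$ does not change $\supp f$. We may therefore assume that $0\in\supp g$, and that $\supp g$ misses a ball $|\xi+\rho\eta|<\rho$ with $|\eta|=1$. For $a,b\in\R^2$ put
\[
V_\lambda(a+ib)=\lambda^{-1}\log\big|\langle g,e^{\lambda((a+ib)\cdot\xi-|\xi|^2/2)}\rangle\big|.
\]
This is plurisubharmonic, and as $\lambda\to\infty$ we have, locally uniformly,
\begin{equation}\label{first}
V_\lambda(a+ib)\le\sup_{\xi\in\supp g}(a\cdot\xi-|\xi|^2/2)+o(1).
\end{equation}
The supremum is a convex function of $a$ bounded by $|a|^2/2$, and it vanishes at $a=s\eta$ for $-\rho\le s\le0$.

Suppose the conclusion fails for this $\eta$. Then for some $\epsilon>0$, some sign, and a sequence $\lambda\to\infty$, the support of $f$ misses the ball of radius $2\epsilon\lambda$ about $\pm\lambda\eta$. The Fourier transform of our test function has modulus $c\lambda^{-1}\exp(\lambda|a|^2/2-|u-\lambda b|^2/2\lambda)$. Along this sequence we therefore have
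\begin{equation}\label{second}
V_\lambda(a\pm i\eta)\le|a|^2/2-\epsilon^2/2+o(1).
\end{equation}

For small $a'\in\R^2$, consider $\sigma\mapsto V_\lambda(a'+\sigma\eta)$ on the rectangle $-\rho\le\re\sigma\le\delta$, $|\operatorname{Im}\sigma|\le2$. By (\ref{first}) it is at most $\delta^2/2+O(|a'|)+o(1)$. By (\ref{second}) it is at most $-\epsilon^2/4$ on the segment $\pm i+[-\epsilon',-\epsilon'/2]$, where $\epsilon'=\min(\epsilon,\rho)/2$. By the Hopf lemma, the harmonic measure of this segment seen from $0$ is at least $c\delta$, with $c>0$ independent of small $\delta$. Hence
\[
V_\lambda(a')\le\delta^2/2-c\delta\epsilon^2/4+O(|a'|)+o(1).
\]
If we fix $\delta$ small, this is bounded by a negative constant for all $a'$ near $0$. The convolutions of $g$ with $\lambda e^{-\lambda|\xi|^2/2}$ then tend to zero uniformly near $0$, which contradicts $0\in\supp g$.
\end{proof}

\subsection{The Limiting Distribution}

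We normalise the Fourier transform as $\hat\psi(w)=\frac1{2\pi}\int\psi(u)e^{i\re(\omega wu)}du$. In this subsection we use the limiting value of $\omega$.

\begin{lemma}\label{ends}
For $b\in C(X)$ and $\psi\in L^2(\C)$,
\begin{align*}
\int_X b(x)|R\psi(x)|^2dx&\longrightarrow\iint b(xn(-z))|\psi(z)|^2dz\,d\mu(x),\\
\int_X b(xa_T)|R\psi(x)|^2dx&\longrightarrow\iint b(x\nb(-w))|\hat\psi(w)|^2dw\,d\mu(x).
\end{align*}
\end{lemma}

\begin{proof}
We may assume $b$ is smooth. Let $B$ be a weak limit point of $\Op(b)$. The operators $\pi(\nb(w/\Lambda))$ converge strongly to multiplication by $e^{-i\re(\omega wu)}$, while $b(\cdot\,\nb(w/\Lambda))\to b$ uniformly. Hence $B$ commutes with all modulations, and is multiplication by a function $B(u)$. Replacing $b$ with $b(\cdot\,n(-z))$ replaces this function with $B(u+z)$, so it is Lipschitz. Testing $B(u+z)$ on $\varphi_\tau$, letting $\tau\to\infty$ and using (\ref{interior}), we obtain $B(z)=\mu(b(\cdot\,n(-z)))$. This is the first formula.

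Similarly, a limit point of $\Op(b(\cdot\,a_T))$ commutes with translations, so it is a Fourier multiplier. Since $\nb(w/\Lambda)a_T=a_T\nb(w)$, replacing $b$ with $b(\cdot\,\nb(-w))$ translates the multiplier in the same way as before. We identify it by testing on $\varphi_{-\tau}$ and applying (\ref{interior}) to $\nu_{T-\tau}$.
\end{proof}

Choose $x$ at random according to $\nu_0$, and put $x'=xa_T$ and $f(\psi)=R\psi(x)/\Phi_0(x)$. Then $f(\varphi)=1$ and $\mathbb E|f(\psi)|^2\le\|\psi\|^2$. If $h_1=\varphi,h_2,\dots$ are the Hermite functions, the joint laws of $(x,x',f(h_1),f(h_2),\dots)$ are therefore tight. We pass to a limit law and keep the same letters.

In the limit $\sum i^{-2}|f(h_i)|^2$ is almost surely finite, so $f$ is a tempered distribution. It is nonzero because $f(\varphi)=1$. For $b\ge0$ and Schwartz $\psi$, lemma \ref{ends} and Fatou's lemma give
\[
\mathbb E\big[b(x)|f(\psi)|^2\big]\le\iint b(yn(-z))|\psi(z)|^2dz\,d\mu(y),
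\]
and there is a similar bound for $\mathbb E[b(x')|f(\psi)|^2]$. The right side vanishes if $\supp b\cdot n(\supp\psi)$ is disjoint from $\KK$. Define $\hat f$ by $\hat f(\hat\psi)=f(\psi)$. Using countably many pairs $(b,\psi)$, we find that almost surely
\[
\supp f\subset\{z:xn(z)\in\KK\},\qquad \supp\hat f\subset\{w:x'\nb(w)\in\KK\}.
\]
The second set is not all of $\C$, because $\KK$ is $MA$-invariant and every $\bar NMA$-orbit in $X$ is dense. Lemma \ref{line} now shows that almost every $x$ has the following property:
\begin{equation}\label{property}
\operatorname{dist}\big(t\eta,\{z:xn(z)\in\KK\}\big)=o(|t|)\quad\text{for some }|\eta|=1 .
\end{equation}
This property is $N$-invariant, and by lemma \ref{ends} the law of $x$ is an average of $N$-translates of $\mu$. Hence (\ref{property}) holds for $\mu$-almost every $x$.

Replacing $x$ with $xa_t$ contracts the set in (\ref{property}) by $e^{-t}$. By Poincar\'e recurrence we conclude that $xn(\R\eta)\subset\KK$ for $\mu$-almost every $x$. Equivalently, $xm\,n(\R)\subset\KK$ for some $m\in M$.

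We now use two consequences of Ratner's theorems \cite{Ra,MS}; see also \cite{MMO}. First, an $n(\R)$-orbit in $X$ is either dense or has closure $\OO v$, where $\OO$ is a closed $H$-orbit and $v\in N$. Secondly, any infinite family of closed $H$-orbits has dense union.

If $\OO v\subset\KK$, then applying $a_t$ and letting $t\to\infty$ gives $\OO\subset\KK$. Let $Z$ be the union of the sets $\OO M$ over the finitely many $\OO\subset\KK$. We have shown that $\mu(ZN)=1$. The forward $A$-orbit of a point of $ZN$ approaches $Z$, so recurrence gives $\mu(Z)=1$, and $\KK=Z$.

\section{Following a Single Plane}
\label{plane}

The \emph{planes} of $x\in X$ are the elements of the sets $\QQ_\OO(x)$ with $\OO\subset Z$, taken up to sign. Put
\[
t^-(q)=\log|\gamma|,\qquad t^+(q)=-\log|\alpha|,\qquad \theta(q_1,q_2)=\re(\bar\omega\beta_2\bar\beta_1).
\]
We say that $q$ \emph{covers} $[t_1,t_2]$ if $t^-\le t_1$ and $t^+\ge t_2$. This means that the geodesic through $x$ stays near the plane between these times. We shall use the following facts, which are immediate from (\ref{action}), without comment.

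\begin{itemize}
\item Passing from $x$ to $xa_t$ subtracts $t$ from $t^\pm$ and preserves $\beta$. For any $t$, there are $O(1)$ planes with $t^-\le t+O(1)$ and $t^+\ge t-O(1)$.
\item For such a plane with $t\in[t_1,t_2]$, thickening by $[t_1,t_2]$ changes $\max(t^-,t_1)$ and $\min(t^+,t_2)$ by $O(1)$. Apart from a rotation common to all planes, it changes $\beta$ by $O(e^{t_1-t^+}+e^{t^--t_2}+e^{t_1-t_2})$.
\end{itemize}

Because $\mu(Z)=1$, lemma \ref{shift} shows that an interval of fixed length, lying in the window of $\nu_\tau$ at distance at least $d$ from its ends, is covered by a plane with $\nu_\tau$-probability
\begin{equation}\label{covered}
1-O(e^{-d})-o(1).
\end{equation}
We shall show that one plane in fact covers almost the whole window.

\begin{prop}\label{single}
For any sequence $L\to\infty$ with $L\le T/100$, the $\nu_0$-probability that some plane covers $[L,T-L]$ tends to $1$. Moreover, $|\omega+i|\ll\Lambda^{-c}$ for an absolute constant $c>0$.
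\end{prop}

The idea is as follows. Suppose an orbit follows different planes $q_1$ and $q_2$ at the two ends of the window. The uncertainty principle forces $\theta(q_1,q_2)$ to be exponentially small. But $\beta_2$ records the direction in which the orbit travels within $q_2$, so this relation lets us predict the future of the orbit from its past. A second application of the uncertainty principle forbids such a prediction.

\subsection{The Local Model}

For $p=(z,w)\in\C^2$ put
\[
h(p)=n(z)\nb(w/\Lambda),\qquad W(p)\psi(u)=e^{-i\re(\omega w(u-z))}\psi(u-z),\qquad dp=(2\pi)^{-2}dz\,dw .
\]
By (\ref{generator}) we have, for Schwartz $\psi$,
\begin{equation}\label{duhamel}
\pi(h(p))\psi-W(p)\psi=\Lambda^{-1}\int_0^1\pi(h(z,sw))E_wW(0,(1-s)w)\psi\,ds .
\end{equation}
Let $j$ be large with $j\le c_0T$, where $c_0$ is a small absolute constant. Let $\BB=\{|p|\le e^{2j}\}$ and $\tau=\pm j$. For $S\subset2\BB$ define
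\[
f_{x,S}=\int_S\overline{\Phi_\tau(xh(p))}\,W(p)\varphi_\tau\,dp\in L^2(\C).
\]
The vectors $W(p)\varphi_\tau$ give a resolution of the identity, and so
\begin{equation}\label{bessel}
\|f_{x,S}\|^2\le\int_S|\Phi_\tau(xh(p))|^2dp .
\end{equation}

By a \emph{packet} we mean a product of Gaussians in $u_1$ and $u_2$, with widths in $[e^{-j},e^j]$, bounded centres and frequencies, and height $O(e^j)$. If $\psi$ is a packet and $p'\in\BB$, then
\begin{equation}\label{local}
R\psi(xh(p'))=\langle W(p')\psi,f_{x,2\BB}\rangle+O_{L^2(dx)}(e^{-10j}).
\end{equation}
To see this, replace $\pi(h(p'))\psi$ with $W(p')\psi$, and expand the latter in the vectors $W(p)\varphi_\tau$. Outside $2\BB$ the coefficients are $O(e^{O(j)}\exp(-ce^{-2j}|p|^2))$, which is negligible. Inside $2\BB$ replace $W(p)\varphi_\tau$ with $\pi(h(p))\varphi_\tau$. By (\ref{duhamel}) the two replacements cost $e^{O(j)}/\Lambda$.

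For $p\in2\BB$, and a plane of $x$ with $|\alpha|\ll e^{-2j}$ and $|\beta|\ll1$, formula (\ref{action}) shows that its coordinates at $xh(p)$ are
\begin{equation}\label{box}
\begin{aligned}
\gamma'&=\gamma+2\re(\bar\beta z)+O(e^{4j}|\alpha|),\qquad\quad \beta'=\beta+\alpha z+\gamma'\bar w/\Lambda,\\
\Lambda\alpha'&=\Lambda\alpha+2\re(\beta w)+O\big(e^{4j}(|\alpha|+|\gamma|/\Lambda)+e^{6j}/\Lambda\big).
\end{aligned}
\end{equation}

Fix a constant $C$. A \emph{$z$-strip} is a set $|\re(\bar\beta_1z)-c_1|\le Ce^{-j/2}$, and a \emph{$w$-strip} is a set $|\re(\beta_2w)-c_2|\le Ce^{-j/2}$, where $\frac12\le|\beta_i|\le2$. We call them \emph{transverse} if $|\re(\bar\omega\beta_2\bar\beta_1)|\ge e^{-j/4}/C$.

\begin{lemma}\label{uncertainty}
Suppose that $E,D\subset X$ have the following properties for every $x\in X$.
\begin{enumerate}
\item The $w$-coordinates of the $p\in\BB$ with $xh(p)\in E$ are covered by at most $C$ $w$-strips.
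\item For each of these strips there are at most $C$ $z$-strips transverse to it, whose union contains the $z$-coordinate of every $p\in2\BB$ with $xh(p)\notin D$.
\end{enumerate}
Then $\nu_{-j}(E)\ll_C\nu_j(D)+e^{-j/2}$. The same holds if $z,\nu_j$ are interchanged with $w,\nu_{-j}$.
\end{lemma}

\begin{proof}
We use (\ref{local}) with $\tau=j$ and $\psi=\varphi_{-j}$. Fix $x$ and one $w$-strip $S'$. Partition $2\BB$ into the set $S_0$ on which $xh(p)\in D$, and sets $S_1,S_2,\dots$ on each of which $z$ lies in one strip transverse to $S'$. For any $f$,
\[
\int_{w\in S'}|\langle W(p)\varphi_{-j},f\rangle|^2dp=\int(1_{S'}*|\varphi_j|^2)\,|\hat f|^2\le\|f\|^2 .
\]
We use this inequality for $f_{x,S_0}$.

Now let $i\ge1$. Up to tails of relative size $O(e^{-10j})$, the function $f_{x,S_i}$ is supported in a doubled $z$-strip, and $1_{S'}*|\varphi_j|^2$ is supported in the doubled $w$-strip. Multiplication by $\re(\bar\beta_1u)$ and the Fourier multiplier $\re(\beta_2w)$ have commutator $\pm i\theta$, where $\theta=\re(\bar\omega\beta_2\bar\beta_1)$. After a linear symplectic change of variables they are a position and $\theta$ times the conjugate momentum. By the one dimensional Hilbert--Schmidt bound, the product of their spectral projections onto intervals of length $\delta$ has norm $O(\delta|\theta|^{-1/2})$. In our case this is $O(e^{-3j/8})$.

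Combining these bounds with (\ref{bessel}), we obtain
\[
\int_\BB1_E(xh(p))|\langle W(p)\varphi_{-j},f_{x,2\BB}\rangle|^2dp\ll\int_{2\BB}\big(1_D(xh(p))+e^{-j/2}\big)|\Phi_j(xh(p))|^2dp .
\]
Integrate over $x$ and divide by the volume of $\BB$. The symmetric statement is proved in the same way.
\end{proof}

\begin{cor}\label{discs}
Let $j=J$ be large and fixed. Suppose that for every $x$, the $w$-coordinates of the $p\in\BB$ with $xh(p)\in E$ lie in $O(1)$ discs of radius $O(e^{-J/2})$. Then $\nu_{-J}(E)\ll e^{-J/2}+o(1)$.
\end{cor}

\begin{proof}
Let $D$ be the set where no plane covers $[-J/2,10J]$. By (\ref{covered}), $\nu_J(D)\ll e^{-J/2}+o(1)$. By (\ref{box}), the $z$-coordinates of the $p\in2\BB$ with $xh(p)\notin D$ lie in $O(1)$ strips. Each disc lies in a $w$-strip transverse to all of these, since we may choose its direction freely.
\end{proof}

We may apply this to the set where two distinct planes cover $[T-10J,T+J/2]$. Distinct planes are uniformly separated, so their coordinates $\pm\beta$ make an angle bounded below, and the two strips given by (\ref{box}) meet inside a disc of the required size. Using lemma \ref{shift} and letting $J\to\infty$, we see that $\mu$ gives no mass to the set where two planes have $\alpha=\gamma=0$. By lemma \ref{shift} again, for any intervals $I$ in the window of $\nu_\tau$ with $|I|\to\infty$,
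\begin{equation}\label{unique}
\nu_\tau(\text{two distinct planes cover }I)\to0 .
\end{equation}

\subsection{Proof of Proposition \ref{single}}

Fix a small $\epsilon>0$, then a large $J$, and then a power of two $\ell_0$ which is large in terms of both. Implied constants will not depend on these choices. We let $\ell$ run over the powers of two in $[\ell_0,T/10]$, and put $j=\epsilon\ell$. We may assume that $j\ge10^4J$ and $\sum_\ell\ell e^{-j/4}\le e^{-J}$.

Let $\Omega_\ell$ be the set of $x$ having planes $q_1,q_2$ such that
\[
q_1\text{ covers }[j,\ell],\qquad T-2\ell\le t^-(q_2)\le T-\ell,\qquad t^+(q_2)\ge T-j .
\]
A prime on a set will denote the set defined by reflecting all times by $t\mapsto T-t$. We shall show that
\begin{equation}\label{goal}
\sum_\ell\nu_0(\Omega_\ell)\ll\epsilon+\epsilon^{-1}e^{-J/2}+o(1).
\end{equation}

\medskip\noindent\emph{Step 1: long stretches rarely end.}
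Let $D_\ell$ be the set where some plane has $-j/2\le t^-\le4j$ and $t^+\ge\ell/2$. For integers $0\le i\le1/(50\epsilon)$ put $\tau_i=T/2-\ell/4+5ij$. We apply lemma \ref{shift} to $\nu_j$ and $\nu_{\tau_i}$, thickening by $[-3j/4,\ell/2]$. This gives
\[
\nu_j(D_\ell)\le\nu_0\big(\text{some plane has }t^-\in[\tau_i-j,\tau_i+5j]\text{ and }t^+\ge T/2\big)+O(e^{-j/4}).
\]
The intervals here lie in $[T/2-\ell/2,T/2-\ell/10]$, and they have bounded overlap as $\ell$ and $i$ vary. Only $O(1)$ planes cover the time $T/2$. Summing over $\ell$ and $i$, and arguing symmetrically for $D'_\ell$, we obtain
\begin{equation}\label{rare}
\sum_\ell\big(\nu_j(D_\ell)+\nu_{-j}(D_\ell')\big)\ll\epsilon+e^{-J}.
\end{equation}

\medskip\noindent\emph{Step 2: the relation between the two planes.}
Consider pairs of planes such that
\begin{equation}\label{pair}
q_1\text{ covers }[3j,\ell-j],\qquad T-3\ell\le t^-(q_2)\le T-\ell/2,\qquad t^+(q_2)\ge T+j/2 .
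\end{equation}
Let $\Omega_\ell^+$ be the set where there is such a pair with $|\theta(q_1,q_2)|\le e^{-j/4}$, and let $E_\ell$ be the set where there is one with $|\theta(q_1,q_2)|>e^{-j/4}$. The thickening $\Omega_\ell[2j,T-j]$ is contained in $\Omega_\ell^+\cup E_\ell\cup D'_\ell$.

The sets $E_\ell$ and $D_\ell$ satisfy the hypotheses of lemma \ref{uncertainty}. Indeed, for a given $x$ only $O(1)$ pairs satisfy (\ref{pair}) at some point of $xh(\BB)$, and for each of them $\theta$ varies by $O(e^{2j-\ell/2})$ on $xh(2\BB)$. By (\ref{box}), the condition $t^+(q_2)\ge T+j/2$ confines $w$ to a strip with parameter $\beta_2$. At any point of $xh(2\BB)$ outside $D_\ell$ we must have $t^-(q_1)<-j/2$, and this confines $z$ to a strip with parameter $\beta_1$.

Lemmas \ref{shift} and \ref{uncertainty} and the bound (\ref{rare}) now give
\begin{equation}\label{angle}
\sum_\ell\nu_0(\Omega_\ell)\le\sum_\ell\nu_{-j}(\Omega_\ell^+)+O(\epsilon+e^{-J}).
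\end{equation}

\medskip\noindent\emph{Step 3: the relation predicts the future.}
For each $\ell$ choose $\kappa_\ell\in[\ell/2,3\ell]$ so that the part of $\Omega_\ell^+$ with $|t^-(q_2)-T+\kappa_\ell|\le1$ has $\nu_{-j}$-measure $\gg\nu_{-j}(\Omega^+_\ell)/\ell$. We shall flow this set backwards, so that the orbit has only just reached $q_2$ at time $T$.

For integers $\kappa\in[j/20,j/10]$ put $t=\ell/2+\kappa_\ell-\kappa$. Let $E_{\ell,\kappa}$ be the set where there are planes with
\[
q_1\text{ covering }[t-\kappa,t+\kappa],\quad|t^-(q_2)-T+\kappa|\le1,\quad t^+(q_2)\ge T+J/2,\quad|\theta(q_1,q_2)|\le e^{-2\kappa}.
\]
Flowing backwards by $\kappa_\ell-\kappa$ shows that
\begin{equation}\label{lower}
\nu_{\tau(\ell,\kappa)}(E_{\ell,\kappa})\gg\nu_{-j}(\Omega_\ell^+)/\ell,\qquad\tau(\ell,\kappa)=-j-\kappa_\ell+\kappa .
\end{equation}

Let $b_{\ell,\kappa}$ be the function (\ref{cutoff}) for the thickening of $E_{\ell,\kappa}$ by $[t-\kappa,T+J/2]$. On its support the conditions on $t^\pm$ hold up to $O(1)$, and $\theta\ll e^{-\kappa-J/2}$. These supports have bounded overlap. Indeed there are $O(1)$ choices for $q_2$, which determines $\kappa$ up to $O(1)$, and $\kappa$ leaves at most two choices for $\ell$.

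We claim that the union of the supports satisfies the hypothesis of corollary \ref{discs}. Fix $x$ and let $|p|\le e^{2J}$. Any plane $q_2$ which is relevant at $xh(p)$ covers the time $T-3J$ at $x$. As before, this leaves $O(1)$ choices for $q_2$, $\kappa$ and $\ell$. These determine $t$, which leaves $O(1)$ choices for $q_1$. For each choice, (\ref{box}) shows that the value of $\theta$ at $xh(p)$ is
\[
\theta+(\gamma_2/\Lambda)\re(\omega\beta_1w)+O(e^{-2\kappa}),\qquad\text{where }|\gamma_2|/\Lambda\asymp e^{-\kappa}.
\]
The bound on $\theta$ therefore determines $\re(\omega\beta_1w)$ up to $O(e^{-J/2})$. The bound on $t^+(q_2)$ determines $\re(\beta_2w)$ to the same accuracy. Since $\theta$ is small and $|\beta_1|,|\beta_2|$ are close to $1$, these two linear forms in $w$ are nearly orthonormal. This proves the claim, and so
\begin{equation}\label{upper}
\sum_{\ell,\kappa}\nu_{-J}(b_{\ell,\kappa})\ll e^{-J/2}+o(1).
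\end{equation}

To compare (\ref{lower}) with (\ref{upper}), we apply lemma \ref{derivative} at each $\tau\in[-T,-J]$ to the sum of those $b_{\ell,\kappa}$ with $\tau(\ell,\kappa)\le\tau$, and integrate over $\tau$. By bounded overlap this sum is $O(1)$ and its $\bar N$-derivative is $O(e^{T+J/2})$. These contribute $O(e^{-J/2})+o(1)$. The $N$-derivative of each $b_{\ell,\kappa}$ contributes $O(e^{-\tau(\ell,\kappa)-t+\kappa})=O(e^{-\ell/4})$. Therefore
\[
\sum_{\ell,\kappa}\nu_{\tau(\ell,\kappa)}(b_{\ell,\kappa})\ll e^{-J/2}+o(1).
\]
There are $\gg\epsilon\ell$ values of $\kappa$ for each $\ell$, so (\ref{lower}) and (\ref{angle}) give (\ref{goal}).

\medskip\noindent\emph{Step 4: conclusion.}
Everything used above is symmetric under $t\mapsto T-t$, if we also interchange $z,\gamma,\nu_\tau$ with $w,\Lambda\alpha,\nu_{-\tau}$. Hence (\ref{goal}) holds for the sets $\Omega'_\ell$ too.

By (\ref{covered}), with $\nu_0$-probability $1-O(e^{-J})-o(1)$ there are planes $q_1$ and $q_2$ covering $[\epsilon\ell_0,\ell_0]$ and $[T-\ell_0,T-\epsilon\ell_0]$. If $\min(t^+(q_1),T-t^-(q_2))\le T/10$, then $x$ lies in some $\Omega_\ell$ or $\Omega_\ell'$. The right side of (\ref{goal}) may be made arbitrarily small. It follows that whenever $L\to\infty$, some plane covers $[L,T/10]$ with probability tending to $1$.

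By lemma \ref{shift} the same is true for any interval of length $T/20$ in $[L,T-L]$. We write $[L,T-L]$ as a union of $O(1)$ such intervals with overlaps of length at least $T/100$. By (\ref{unique}) their planes all coincide with probability tending to $1$, which proves the first assertion.

Now let $j=cT$ for a fixed $0<c\le c_0$, and define
\[
D=\{x:\text{ some plane covers }[3j,T-3j]\text{ and has }t^-\ge-j/2\}.
\]
The first assertion and (\ref{unique}) give
\begin{equation}\label{Dsmall}
\nu_j(D)\to0,\qquad\nu_{-j}(D')\to0 .
\end{equation}
Let $E$ be the set where some plane covers $[2j,T+j/2]$, so that $\nu_{-j}(E)\to1$. We have $\theta(q,q)=|\beta|^2\re\omega$. If $|\re\omega|\ge e^{-j/4}$, then lemma \ref{uncertainty} applies to $E$ and $D$ as in step 2, with $q_1=q_2$. For large $n$ this contradicts (\ref{Dsmall}). Hence $|\re\omega|<\Lambda^{-c/4}$, and since $k\ge0$ the second assertion follows. \qed

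\section{Nonvanishing of Periods}
\label{periods}

We finish the proof of proposition \ref{key} by showing that $\Phi_0$ is large and nearly constant on one of the orbits $\OO\subset Z$. Write
\[
\|F\|_\OO^2=\Lambda^{-1}\int_\OO|F|^2 .
\]

\begin{lemma}\label{trace}
There is a fixed Schwartz seminorm $\mathcal S$ such that $\|R\psi(\cdot\,h(p))\|_\OO\ll\mathcal S(\psi)$ for all Schwartz $\psi$ and $|p|\le\Lambda^{1/10}$.
\end{lemma}

\begin{proof}
For $y\in\OO$, apply the Sobolev inequality on a small fixed cube to the function
\[
(\vartheta,s,s')\mapsto e^{-ik\vartheta}R\psi\big(yh(p)m_\vartheta h(is,is')\big).
\]
By the formulas for $\pi$, its derivatives have the same form, with $\psi$ replaced by a bounded combination of fixed polynomial differential operators applied to $\psi$. It remains to integrate over $y$.

The map $(y,\vartheta,s,s')\mapsto yh(p)m_\vartheta h(is,is')$ sends the product measure to a measure on $X$ with density $O(\Lambda)$. To see this, conjugate by $a_{T/2}$. This takes $h(p)$ close to the identity, and takes $h(is,is')$ to $n(is/\sqrt\Lambda)\nb(is'/\sqrt\Lambda)$. The claim then follows because $M$, $n(i\R)$ and $\nb(i\R)$ are together transverse to $H$.
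\end{proof}

From now on let $j=cT$ with $c$ sufficiently small. We replace $\omega$ with $-i$ in the definition of $W(p)$, which by proposition \ref{single} adds a term of size a negative power of $\Lambda$ to (\ref{duhamel}). By lemma \ref{trace}, the proof of (\ref{local}) then shows that (\ref{local}) also holds with the error measured in $\|\cdot\|_\OO$.

The next lemma says that on $\OO$, the vector $R\psi$ depends asymptotically only on the line integral $\II(\psi)$.

\begin{lemma}\label{restrict}
Let $\psi=\varphi_t$ with $|t|\le j/4$, or let $\psi=W(p)\varphi$ with $p$ in a fixed bounded set. Then, uniformly in $\psi$,
\[
\Big\|R\psi-\frac{\II(\psi)}{\II(\varphi)}\Phi_0\Big\|_\OO\to0 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal F_1$ be the Fourier transform in $u_1$. We have $\mathcal F_1\psi=\II(\psi)a(\xi)b(u_2)$, where $\II(\psi)=O(1)$. Here $a$ and $b$ are bounded Gaussians which equal $1$ at $0$ and have derivatives $O(e^{j/4})$. Similarly $\mathcal F_1\varphi=\II(\varphi)a_0b_0$. Define $\psi_1$ and $\psi_2$ by
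\[
\mathcal F_1\psi_1=a(b-b_0),\qquad\mathcal F_1\psi_2=(a-a_0)b_0 .
\]
Each is a difference of two packets, and it suffices to show that $\|R\psi_1\|_\OO$ and $\|R\psi_2\|_\OO$ tend to zero.

For real $p'=(z,w)$ we have $\OO h(p')=\OO$ and $W(p')\psi_1(u)=e^{-iwu_2}\psi_1(u-z)$. By Plancherel's theorem,
\[
\int_{\R^2}|\langle W(p')\psi_1,f\rangle|^2dp'\ll\int|\mathcal F_1\psi_1|^2|\mathcal F_1f|^2 .
\]
We apply this to $f=f_{y,2\BB}$, with $\tau=j$ and $y\in\OO$. The part of $f$ coming from $|z_2|\le e^{-j/2}$ is supported in $|u_2|\le2e^{-j/2}$ up to a negligible tail, and there $\mathcal F_1\psi_1=O(e^{-j/4})$. For the rest of $f$ we use $\mathcal F_1\psi_1=O(1)$. Integrating (\ref{local}) over $y\in\OO$ and $p'\in\BB\cap\R^2$, and using (\ref{bessel}), we obtain
\[
\|R\psi_1\|_\OO^2\ll e^{-4j}\int_{2\BB}\big(e^{-j/2}+1_{|z_2|>e^{-j/2}}\big)\|\Phi_j(\cdot\,h(p))\|_\OO^2\,dp+o(1).
\]

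The plane $Q_0\circ h(p)$ has $\gamma=2z_2$ and $\Lambda\alpha=-2w_2+2z_2|w|^2/\Lambda$, so it covers $[3j,T-3j]$. Because $|\Phi_j|$ is $M$-invariant, the integrand depends only on $(\alpha,\gamma)$. For fixed $(z_1,w_1)$ we have $dz_2\,dw_2\asymp\Lambda\,d\alpha\,d\gamma$, and $(z_1,w_1)$ ranges over a set of area $O(e^{4j})$. By (\ref{unfold}) the right side is therefore $O(e^{-j/2}+\nu_j(D))+o(1)$, which tends to zero by (\ref{Dsmall}).

The argument for $\psi_2$ is the same. We take $\tau=-j$, note that $W(p)\varphi_{-j}$ has frequency $\xi=-w_2$ in $u_1$, and use $D'$ in place of $D$.
\end{proof}

By proposition \ref{single} there is a fixed $L$ such that, for large $n$, some plane covers $[L,T-L]$ with $\nu_0$-probability at least $1/2$. Passing to a subsequence, we may choose one orbit $\OO$ which supplies this plane with probability $\gg1$. Formula (\ref{unfold}) then gives
\[
\iint_{|s|,|s'|\le e^L}\|\Phi_0(\cdot\,h(is,is'))\|_\OO^2\,ds\,ds'\gg1 .
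\]
By (\ref{duhamel}) and lemmas \ref{trace} and \ref{restrict}, the integrand is $O_L(\|\Phi_0\|_\OO^2)+o(1)$. Hence $\|\Phi_0\|_\OO\gg_L1$.

We write $F\approx F'$ if $\|F-F'\|_\OO\to0$. For real $s$ we have $\II(W(s,0)\varphi)=\II(W(0,s)\varphi)=\II(\varphi)$. The same lemmas therefore give, uniformly for $|s|\le1$,
\[
\Phi_0(\cdot\,n(s))\approx\Phi_0,\qquad\Phi_0(\cdot\,\nb(s/\Lambda))\approx\Phi_0 .
\]
Translating the second relation by $a_{-T}$ gives $\Phi_T(\cdot\,\nb(s))\approx\Phi_T$.

We also have $\II(\varphi_t)=\II(\varphi)$, so $\Phi_t\approx\Phi_0$ for $|t|\le j/4$. As $A$ preserves $\OO$, it follows that $\Phi_{t'+t}\approx\Phi_{t'}$ for all $t'$. A bounded number of such steps gives $\Phi_T\approx\Phi_0$.

The restriction of $\Phi_0$ to $\OO$ is thus almost invariant under $n(s)$ and $\nb(s)$ for $|s|\le1$, and these elements generate $H$. Since $\OO$ is compact, $H$ has no almost invariant vectors in the orthogonal complement of the constants in $L^2(\OO)$. Hence $\Phi_0$ is within $o(1)$ of its mean value in the norm $\|\cdot\|_\OO$. Because $\|\Phi_0\|_\OO\gg_L1$, this mean value is nonzero for large $n$. Together with section \ref{support} and proposition \ref{single}, this proves proposition \ref{key}.

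\section{Classification and Geometric Consequences}
\label{conclusion}

\begin{proof}[Proof of theorem \ref{main}]
Suppose that $Z=\supp\mu$ is not $X$. By proposition \ref{key}, $Z$ comes from finitely many surfaces $\Sigma_i$. By the same proposition and lemma \ref{functional}, we have $k_n\to\infty$, and $k_n$ is even and $r_n=0$ for large $n$.

The measures $\mu_{\Sigma_i}$ are mutually singular. By theorem \ref{scars}, the product of any two distinct functions $R_{\Sigma_i,k}\varphi_{T/2}$ therefore tends to zero in $L^1(X)$. It follows that the nonzero $R_{\Sigma_i,k}$ are asymptotically orthonormal, and that the lifts of $\sum c_iR_{\Sigma_i,k}$ tend to $\sum|c_i|^2\mu_{\Sigma_i}$. This holds for any finite set of surfaces, so every finite convex combination occurs.

Write $R_n=R_n'+R_n''$, where $R_n'$ is in the span of the $R_{\Sigma_i,k_n}$ and $R_n''$ is orthogonal to it. Suppose that $\|R_n''\|$ is bounded below along a subsequence. The lifts of $R_n$ and $R'_n$ both concentrate on $Z$, so the maps $R_n''/\|R''_n\|$ have a quantum limit supported in $Z$. By (\ref{orthogonal}) their periods on all the orbits in $Z$ vanish, which contradicts proposition \ref{key}. Hence $\|R_n''\|\to0$, and the theorem follows.
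\end{proof}

\begin{proof}[Proof of theorem \ref{mass}]
Only finitely many surfaces miss $U$, since any infinite family of them is dense. Suppose there is a sequence of sections satisfying the hypothesis with $\int_U|s_n|^2\to0$. Sections with bounded $\Lambda$ lie in finitely many finite dimensional spaces of real analytic sections, so we must have $\Lambda_n\to\infty$.

Let $\mu$ be a quantum limit of the sequence. By lemma \ref{project}, $\mu$ gives no mass to the preimage of $U$. By proposition \ref{key}, for large $n$ in the subsequence $R_n$ has a nonzero period on a surface disjoint from $U$, and $k_n\to\infty$. This contradicts lemma \ref{functional} and (\ref{orthogonal}).
\end{proof}

Theorems \ref{scars} and \ref{mass} characterise the presence of totally geodesic surfaces in terms of eigenfunctions. The manifold $Y$ contains no closed totally geodesic surface if and only if, for every nonempty open set, the masses of all automorphic sections on that set are bounded below. Both cases occur; see \cite{KM} for examples.

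In small weight, the automorphic sections with $l=k=0$, $1$ and $2$ include the eigenfunctions of the Laplacian, the eigenspinors of the Dirac operator, and the coexact eigenforms of the curl operator $*d$. By theorem \ref{mass}, the mass of all of these on a given open set is bounded below, on every closed hyperbolic three manifold.

In large weight, the multiplicity of $\pi_{2m,0}$ in $L^2(X)$ is the dimension of the space of harmonic $1$-forms with values in the local system $\operatorname{Sym}^{m-1}\otimes\overline{\operatorname{Sym}^{m-1}}$; see \cite{BW}. Theorem \ref{main} therefore says that strong scarring on $Y$ occurs only for forms of cohomological type. By (\ref{orthogonal}), the forms which scar are asymptotically combinations of those which represent the periods along totally geodesic surfaces.

\begin{thebibliography}{MMO}

\bibitem[AN]{AN} N. Anantharaman, S. Nonnenmacher, \emph{Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold}, Ann. Inst. Fourier 57 (2007).

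\bibitem[BW]{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, Ann. of Math. Studies 94, 1980.

\bibitem[BO]{BO} U. Bunke, M. Olbrich, \emph{On quantum ergodicity for vector bundles}, arXiv:math/0411558.

\bibitem[Co]{Co} A. Cohen, \emph{Fractal uncertainty in higher dimensions}, arXiv:2305.05022.

\bibitem[DJ]{DJ} S. Dyatlov, L. Jin, \emph{Semiclassical measures on hyperbolic surfaces have full support}, Acta Math. 220 (2018).

\bibitem[FJ]{FJ} M. Flensted-Jensen, \emph{Discrete series for semisimple symmetric spaces}, Ann. of Math. 111 (1980).

\bibitem[GMS]{GMS} I. M. Gelfand, R. A. Minlos, Z. Ya. Shapiro, \emph{Representations of the rotation and Lorentz groups and their applications}, Pergamon, 1963.

\bibitem[Ke]{Ke} D. Kelmer, \emph{Arithmetic quantum unique ergodicity for symplectic linear maps of the multidimensional torus}, Ann. of Math. 171 (2010).

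\bibitem[KM]{KM} E. Kim, N. Miller, \emph{Semiclassical measures on hyperbolic manifolds}, arXiv:2503.01528.

\bibitem[Ma1]{Ma1} S. Marshall, \emph{Triple product $L$ functions and quantum chaos on $SL(2,\C)$}, arXiv preprint, 2010.

\bibitem[Ma2]{Ma2} S. Marshall, \emph{Mass equidistribution for automorphic forms of cohomological type on $GL_2$}, arXiv:1006.3305.

\bibitem[MMO]{MMO} C. McMullen, A. Mohammadi, H. Oh, \emph{Horocycles in hyperbolic 3-manifolds}, Geom. Funct. Anal. 26 (2016).

\bibitem[Mi]{Mi} J. Millson, \emph{A remark on Raghunathan's vanishing theorem}, Topology 24 (1985).

\bibitem[MS]{MS} S. Mozes, N. Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem[NV]{NV} P. Nelson, A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021).

\bibitem[Ra]{Ra} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).

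\bibitem[RS]{RS} Z. Rudnick, P. Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. 161 (1994).

\bibitem[SS]{SS} Z. Shem-Tov, L. Silberman, \emph{Arithmetic quantum unique ergodicity for products of hyperbolic 2- and 3-spaces}, arXiv preprint, 2022.

\bibitem[SV]{SV} L. Silberman, A. Venkatesh, \emph{On quantum unique ergodicity for locally symmetric spaces I}, arXiv:math/0407413.

\bibitem[Sj]{Sj} J. Sj\"ostrand, \emph{Singularit\'es analytiques microlocales}, Ast\'erisque 95 (1982).

\bibitem[TW]{TW} Y. L. Tong, S. P. Wang, \emph{Geometric realization of discrete series for semisimple symmetric spaces}, Invent. Math. 96 (1989).

\end{thebibliography}

\end{document}
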